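\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Ex{{\mathbb E}}
\def\Sel{{\rm Sel}}
\def\Gal{{\rm Gal}}
\def\Hom{{\rm Hom}}
\def\Mat{{\rm Mat}}
\def\rk{{\rm rk}\,}
\def\ur{{\rm ur}}
\def\ord{{\rm ord}}
\def\cS{{\mathcal S}}
\def\cL{{\mathcal L}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Almost all elliptic curves over $\Q$, ordered by a nearly naive height, satisfy the Birch and Swinnerton-Dyer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the naive height of an elliptic curve over $\Q$, and $H_0$ the least naive height of its quadratic twists. We prove that, for every $0<\theta<1$, the Birch and Swinnerton-Dyer rank conjecture holds for $100\%$ of elliptic curves ordered by $\max\{H_0,H^\theta\}$. For $\theta=1$, which gives the naive height, we obtain $83.8\%$. Both results are deduced from theorems on Selmer groups by means of the recently announced $p$-converse theorem.
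\end{abstract}

\tableofcontents

\section{Introduction}

For integers $A,B$ with $\Delta:=-4A^3-27B^2\neq0$, let $E_{A,B}$ be the curve $y^2=x^3+Ax+B$. We call it {\it twist-minimal} if no prime $\ell$ satisfies both $\ell^2\mid A$ and $\ell^3\mid B$. Each elliptic curve $E$ over $\Q$ is, in exactly one way, the quadratic twist $E_{A,B}^d=E_{d^2A,d^3B}$ of a twist-minimal curve by a squarefree integer $d>0$. Its naive height is
$$H(E)=d^6H_0(E),\qquad\mbox{where}\quad H_0(E):=\max\{4|A|^3,27B^2\}.$$
For $0<\theta\leq1$ we set
$$H_\theta(E):=\max\{H_0(E),H(E)^\theta\}.$$
Thus $H^\theta\leq H_\theta\leq H$, and $H_1$ is the naive height. Our main result is the following.

\begin{theorem}\label{main}
Let $0<\theta<1$. When all elliptic curves over $\Q$ are ordered by $H_\theta$, a density of $100\%$ satisfy the Birch and Swinnerton-Dyer rank conjecture and have finite Tate--Shafarevich group. Half have algebraic and analytic rank~$0$, and half have algebraic and analytic rank~$1$.
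\end{theorem}

At the endpoint $\theta=1$ we prove less:

\begin{theorem}\label{naive}
When ordered by naive height, at least $83.8\%$ of elliptic curves over $\Q$ satisfy the Birch and Swinnerton-Dyer rank conjecture and have finite Tate--Shafarevich group.
\end{theorem}

Bhargava, Skinner, and Zhang \cite{BSZ} proved Theorem~\ref{naive} with $66.48\%$ in place of $83.8\%$. The converse theorems available to them imposed local conditions on the curve. These conditions are removed in the preprints \cite{OA1,OA2}, whose result we recall as Theorem~\ref{converse}. Together with the work of Bhargava and Shankar \cite{BS5}, that result gives $83.75\%$, which is the best earlier bound known to us.

The gain in Theorem~\ref{naive} is therefore small, and we do not reach $100\%$ for the naive height. Nor can one let $\theta$ tend to $1$ in Theorem~\ref{main}: for $\theta<1$, a typical curve with $H_\theta<X$ has $d$ of size $X^{(1/\theta-1)/6}$, whereas for $\theta=1$ it has $d$ bounded.

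Let $r_p(E)$ denote the corank of the $p^\infty$-Selmer group of $E$. We deduce Theorem~\ref{main} from the next statement, whose proof uses no converse theorem.

\begin{theorem}\label{box}
Fix $C>0$. Let $X\to\infty$, and suppose that $\exp((\log\log X)^{200})\leq D\leq X^C$. Among the pairs $(E,d)$ with $E$ twist-minimal, $H(E)<X$, and $0<d\leq D$ squarefree, the proportions having $r_2(E^d)=0$ and $r_2(E^d)=1$ both tend to $1/2$.
\end{theorem}

For a fixed curve $E$ and $D\to\infty$, the corresponding statement is a theorem of Smith \cite{Sm1,Sm2}. In Theorem~\ref{box} the curve varies, and the twist may be smaller than any power of its height.

From Smith's work we take the ideas of arranging twists in product sets and of studying higher Selmer groups through iterated differences. We group the twists into cubes $\{0,1\}^n$, with $n$ large but fixed. On such a cube, the $2$-Selmer groups are described by a single random Lagrangian subspace, much as in the model of Klagsbrun, Mazur, and Rubin \cite{KMR2}. To show this uniformly in $E$, we use the Chebotarev theorem of Lemke Oliver and Smith \cite{LOS}.

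The $2^k$-Selmer groups on the cube embed in the kernels of $2$-adic matrices, whose entries modulo $2^k$ are polynomials of bounded degree on the cube. The main point is that nothing more need be known about these entries. We prove in \S3 that, for most Lagrangians, {\it every} such family of matrices has a large kernel only rarely. Theorems~\ref{main} and~\ref{box} are deduced in \S4. Theorem~\ref{naive} is proved in \S5, by comparing the root numbers of the twists by $\pm1$ and $\pm2$.

\section{Preliminaries}

We state here the results from the literature on which the proofs rest.

\subsection{A criterion for algebraic and analytic rank 0 or 1}

\begin{theorem}[\cite{OA1,OA2}]\label{converse}
Let $E$ be an elliptic curve over $\Q$ and $p$ a prime. If $r_p(E)\leq1$, then the algebraic and analytic ranks of $E$ both equal $r_p(E)$, and the Tate--Shafarevich group of $E$ is finite.
\end{theorem}

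This theorem is at present available in preprint form; see \cite{BT} for an exposition when $p$ is odd. We use it with $p=2$ for Theorem~\ref{main} and with $p=5$ for Theorem~\ref{naive}, in each case only at the last step.

\subsection{Selmer averages and root numbers}

We write $w(E)=\prod_vw_v(E)$ for the root number of $E$.

\begin{theorem}[Bhargava--Shankar \cite{BS2,BS5}]\label{BS}
Order elliptic curves over $\Q$ by naive height.
\begin{itemize}
\item[{\rm (a)}] The average sizes of $\Sel_2(E)$ and $\Sel_5(E)$ are $3$ and $6$.
\item[{\rm (b)}] At least $55.01\%$ of curves satisfy $w(E)=-w(E^{-1})$.
\item[{\rm (c)}] Consider a family defined by a congruence condition on $(A,B)$ at each prime $\ell$, and possibly by the sign of $\Delta$. If for all large $\ell$ the condition holds whenever $\ell^2\nmid\Delta$, then the density of the family is the product of its local densities.
\end{itemize}
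\end{theorem}

Part (b) is the construction of \cite[\S5]{BS5}, and part (c) is \cite[Thm.~3.17]{BS2}. We also use the theorem of Dokchitser and Dokchitser \cite{DD} that $w(E)=(-1)^{\dim\Sel_p(E)}$ when $E(\Q)[p]=0$.

\subsection{The Chebotarev density theorem for most fields}

The following is a weak form of the averaged Chebotarev theorem of \cite{LOS}.

\begin{theorem}[Lemke Oliver--Smith]\label{cheb}
Fix $n$ and $\eta>0$. There are $c,c'>0$ such that, for $Q\geq3$, all but $O(Q^\eta)$ of the Galois fields $K$ with $1<[K:\Q]\leq n$ and $|{\rm disc}\,K|\leq Q$ satisfy
$$\sum_{p\leq P}\chi({\rm Frob}_p)\ll P\exp(-c\sqrt{\log P})$$
for all $P\geq(\log Q)^{c'}$ and all faithful irreducible characters $\chi$ of $\Gal(K/\Q)$.
\end{theorem}

\subsection{Local conditions for quadratic twists}

Let $E=E_{A,B}$ and $f(x)=x^3+Ax+B$. We identify $E^d[2]$ with $E[2]$, and let $W_v^d\subset H^1(\Q_v,E[2])$ be the image of $E^d(\Q_v)/2E^d(\Q_v)$. It depends only on the square class of $d$ in $\Q_v$. The {\it type} of a prime $\ell\nmid2\Delta$ is the number of roots of $f$ modulo $\ell$, namely $0$, $1$, or $3$. The following facts are standard; see \cite[\S4]{PR}, \cite[\S\S3,\,5]{KMR1}, and \cite[\S2]{MR}.
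\begin{itemize}
\item[(L1)] There are quadratic forms $q_v$ on the groups $H^1(\Q_v,E[2])$ that induce the Tate pairings and have sum zero on global classes. Each $W_v^d$ is its own orthogonal complement, and $q_v$ vanishes on it.
\item[(L2)] If $\ell\nmid2d$ and $\ell^2\nmid\Delta$, then $E(\Q_\ell^\ur)$ is $2$-divisible and $W_\ell^d$ is the unramified subgroup $H^1_\ur$.
\item[(L3)] If $\ell$ has type $0$, $1$, or $3$, then $H^1(\Q_\ell,E[2])$ has dimension $0$, $2$, or $4$, respectively. If moreover $\ell\,\|\,d$, then $W_\ell^d\cap H^1_\ur=0$.
\item[(L4)] (Poitou--Tate duality.) Impose local conditions equal to their own orthogonal complements, almost all unramified, at the places outside a finite set $S$. Then the image in $\bigoplus_{v\in S}H^1(\Q_v,E[2])$ of the resulting group of global classes is its own orthogonal complement.
\end{itemize}

\section{Kernels of 2-adic matrices on a cube}

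This section involves no elliptic curves. Its goal is Theorem~\ref{cube}.

\subsection{Setup and notation}

We write $\Ex$ for an average, and $e(z)=e^{2\pi iz}$ for $z\in\Q_2/\Z_2$. For a set of indices $I$, we let $1_I$ be its indicator vector, and $G[I]$ the corresponding principal submatrix of a matrix $G$.

Let $R=R_N$ be the ring of functions $\F_2^N\to\Z_2$ spanned over $\Z_2$ by the characters $(-1)^\lambda$, where $\lambda$ runs through the linear forms. Let $R'=R'_N$ be the $\Z_2$-module whose basis consists of $1$ and the $\{0,1\}$-valued functions $[\lambda]=(1-(-1)^\lambda)/2$, for $\lambda\neq0$. We use the following properties.
\begin{itemize}
\item[(R1)] The rings $R$ are preserved by affine substitutions, and their elements are constant modulo~$2$. A square matrix over $R$ that is invertible modulo $2$ is invertible over $R$, because the ring of all $\Z_2$-valued functions is integral over $R$.
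\item[(R2)] We have $2R'\subset R\subset R'$. Also $RR'\subset R'$, because $(-1)^\mu[\lambda]=[\lambda+\mu]-[\mu]$.
\item[(R3)] If $F\in R$ and $h\in\F_2^N$, then $D_hF(t):=F(t+h)-F(t)$ lies in $2R$. Moreover, $F(t)=\sum_S2^{|S|}c_S\prod_{s\in S}t_s$ with $c_S\in\Z_2$, where we regard each $t_s$ as $0$ or $1$.
\end{itemize}

To $F=c_0+\sum c_\lambda[\lambda]\in R'$ we attach the symmetric multilinear forms
$$\sigma_m(F)(h_1,\dots,h_m)=\sum_\lambda c_\lambda\,\lambda(h_1)\cdots\lambda(h_m)\in\F_2\qquad(m\geq1).$$
They depend linearly on the class of $F$ in $R'/2R'$. The reduction of $F$ modulo $2$ is an affine function with linear part $\sigma_1(F)$. Setting two arguments of $\sigma_m(F)$ equal gives $\sigma_{m-1}(F)$. Finally, since $D_h[\lambda]=[\lambda](h)\,(-1)^\lambda$, we have
\begin{equation}\label{deriv}
D_{h_1}\cdots D_{h_m}F\equiv2^{m-1}\sigma_m(F)(h_1,\dots,h_m)\pmod{2^m}.
\end{equation}
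These forms are instances of the nonclassical multilinear forms of Tao and Ziegler \cite{TZ}.

\subsection{An exponential sum and a lower bound for ranks}

\begin{lemma}\label{expsum}
For each $m\geq2$ there is $\gamma_m>0$ such that, for all $N$ and all $F\in R'_N$,
$$|\Ex_t\,e(F(t)/2^m)|\leq2^{-\gamma_m\rk\sigma_2(F)}.$$
\end{lemma}

\begin{proof}
Let $b_m=\Ex(-1)^{\sigma_m(F)}$. By $m$ applications of the Cauchy--Schwarz inequality and (\ref{deriv}), the $2^m$-th power of the left side is at most $b_m$. We have $b_2=2^{-\rk\sigma_2(F)}$. So it suffices to show that $b_m\leq b_{m-1}^\gamma$ for $m\geq3$, where $\gamma=\log_2(4/3)$.

Fix $h_4,\dots,h_m$, and put $\tau(x,y,z)=\sigma_m(F)(x,y,z,h_4,\dots,h_m)$. Then $\tau(x,y,y)$ is a bilinear form in $x$ and $y$, of rank $\rho$ say, and $b_{m-1}$ is the average of $2^{-\rho}$ over the $h_i$. Choose coordinates $x_i$ and vectors $y_1,\dots,y_\rho$ with $\tau(x,y_i,y_i)=x_i$ for $i\leq\rho$, and fix the $x_i$ with $i>\rho$. The symmetric matrix $T(x)=(\tau(x,y_i,y_j))$ has affine entries and diagonal $x_1,\dots,x_\rho$.

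In characteristic $2$, only involutions contribute to the determinant of a symmetric matrix. Also, an affine function on $\F_2^\rho$ equals its own square. Hence $\det T(x)[I]$ equals $\prod_{i\in I}x_i$ plus a function of degree less than $|I|$. On the set where $\rk T(x)\leq s$, every monomial of degree greater than $s$ can therefore be rewritten in lower degree. So this set has at most $\sum_{j\leq s}\binom\rho j$ elements. It follows that
$$\Ex_{x,y,z}(-1)^{\tau(x,y,z)}=\Ex_x\,2^{-\rk\tau(x,\cdot,\cdot)}\leq2^{-\rho}\sum_j\binom\rho j2^{-j}=(2^{-\rho})^\gamma.$$
We conclude by averaging over the $h_i$ and applying Jensen's inequality.
\end{proof}

Call a matrix $M\in\Mat_a(R'_N)$ {\it full} if the image of the affine map $t\mapsto\bar M(t):=M(t)\bmod2$ is exactly the space of alternating $a\times a$ matrices. We do not assume that $M(t)$ itself is alternating. For $u,v\in\F_2^a$, put $\sigma_{u,v}=\sigma_2(u^TMv)$. This is independent of the lifts of $u$ and $v$, and is bilinear in $(u,v)$.

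\begin{lemma}\label{rank}
Fix $K$ and $\eta>0$. If $a$ is sufficiently large and $M$ is full, then $\rk\sigma_{u,v}\leq Ka$ for at most a proportion $\eta$ of the pairs $(u,v)$.
\end{lemma}

\begin{proof}
Suppose not, and fix an integer $s>128K$. Choose $v,u_0,\dots,u_s$ at random, and let $U$ be the span of $u_1,\dots,u_s$. By Cauchy--Schwarz, with probability at least $\eta^{2^s}$ we have $\rk\sigma_{u,v}\leq Ka$ for every $u\in u_0+U$. For large $a$ we may thus fix $u_0$ and $U$, with $\dim U=s$, so that this holds for a set of $v$ of density at least $\eta^{2^s}/2$. By Bogolyubov's lemma \cite[Ch.~4]{TV}, the sums of four such $v$ contain a subspace of codimension bounded independently of $a$. We obtain a subspace $W$ of dimension $b\geq a/2$ with $U\cap W=0$ and
\begin{equation}\label{small}
\rk\sigma_{u,w}\leq8Ka\qquad(u\in U,\ w\in W).
\end{equation}

Let $w_1,\dots,w_b$ be a basis of $W$. We have $\sigma_{u,w}(h,h)=u^T(\bar M(h)-\bar M(0))w$, and every bilinear form on $U\times W$ extends to an alternating form on $\F_2^a$. Since $M$ is full, there are vectors $h_{ij}$ such that $\sigma_{u_{i'},w_{j'}}(h_{ij},h_{ij})=1$ exactly when $(i',j')=(i,j)$. Let $\Sigma$ be the Gram matrix of $\sum\xi_i\zeta_j\sigma_{u_i,w_j}$ on these $sb$ vectors, where the $\xi_i$ and $\zeta_j$ are indeterminates. It is symmetric, with diagonal entries $\xi_i\zeta_j$.

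We claim that $\det\Sigma\neq0$. Suppose that $\Sigma z=0$ for a vector $z$ over $\F_2(\xi,\zeta)$. Put $\partial=\partial/\partial\xi_i$ and $\partial'=\partial/\partial\zeta_j$. Then $(\partial\Sigma)z=\Sigma\,\partial z$, and likewise for $\partial'$. Applying $\partial\partial'$ to $\Sigma z=0$ and multiplying by $z^T$ gives
$$z_{ij}^2=z^T(\partial\partial'\Sigma)z=(\partial z)^T\Sigma\,\partial'z+(\partial'z)^T\Sigma\,\partial z=0.$$
Hence $z=0$, which proves the claim.

By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, a nonzero polynomial of degree $g$ vanishes to order at most $g/4$ at some point with coordinates in $\F_4$. The degree of $\det\Sigma$ is $2sb$, and its order of vanishing at a point is at least the corank of $\Sigma$ there. So $\Sigma$ has rank at least $sb/2\geq sa/4$ at some such point. But at that point $\Sigma$ is an $\F_4$-linear combination of four matrices to which (\ref{small}) applies. Thus $sa/4\leq32Ka$, contrary to the choice of $s$.
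\end{proof}

\subsection{An upper bound on the proportion of matrices having large kernel}

We say that a square matrix over $\Z_2$ is {\it $k$-degenerate} if its kernel modulo $2^k$ contains a copy of $(\Z/2^k\Z)^2$.

\begin{proposition}\label{kernel}
For each $k$ there is $a_0(k)$ such that, if $a\geq a_0(k)$ and $M\in\Mat_a(R'_N)$ is full, then $M(t)$ is $k$-degenerate for at most a proportion $2^{1-k}$ of the $t\in\F_2^N$.
\end{proposition}

\begin{proof}
The matrix $\bar M(t)$ is a uniformly random alternating matrix. So $i$ given independent vectors lie in its kernel with probability $2^{-ia+i(i+1)/2}$. In particular, each moment of $\#\ker\bar M(t)$ is bounded independently of $a$.

Let $n_j(t)$ count the $v\in(\Z/2^j\Z)^a$ with $M(t)v=0$ whose reduction $\bar v$ modulo $2$ is nonzero. Then $\Ex\,n_1<2$. We show that, as $a\to\infty$, uniformly in $M$,
\begin{equation}\label{recursion}
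\Ex\,n_{j+1}\leq2\,\Ex\,n_j+o(1).
\end{equation}
This suffices: it gives $\Ex\,n_k\leq2^k+o(1)$, while $n_k(t)\geq\frac34\cdot4^k$ if $M(t)$ is $k$-degenerate.

Fix integral representatives of all vectors. If $M(t)v\equiv0\pmod{2^j}$, then the number of lifts of $v$ to the kernel modulo $2^{j+1}$ is
$$\sum_{u\in\ker\bar M(t)}e(u^TM(t)v/2^{j+1}).$$
Sum this over the $v$ counted by $n_j(t)$, and average over $t$. The terms with $u\in\{0,\bar v\}$ contribute at most $2\,\Ex\,n_j$. In the other terms $u$ and $\bar v$ are independent. Choose $K$ with $\gamma_{j+1}K>j+1$.

By Lemma~\ref{rank}, there are $o(4^a)$ independent pairs $(u,\bar v)$ with $\rk\sigma_{u,\bar v}\leq Ka$. Each lies in $\ker\bar M(t)$ with probability $2^{3-2a}$. Given that it does, $\bar M(t)$ induces a uniformly random alternating form on the quotient by the pair, and there are at most $(\#\ker\bar M(t))^{j-1}$ choices of $v$ above $\bar v$. These pairs therefore contribute $o(1)$.

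For each remaining pair $(u,v)$, we detect the conditions $M(t)v\equiv0\pmod{2^j}$ and $\bar M(t)u=0$ with additive characters. Its contribution becomes an average, over vectors $y$ and $z$, of $\Ex_t\,e(F(t)/2^{j+1})$, where
$$F=(u+2y)^TMv+2^jz^TMu\equiv u^TMv\pmod{2R'}.$$
By Lemma~\ref{expsum} this is at most $2^{-\gamma_{j+1}Ka}$ in absolute value. There are at most $2^{(j+1)a}$ pairs $(u,v)$, so (\ref{recursion}) follows.
\end{proof}

\subsection{Random Lagrangians}\label{lagr}

Give $(\F_2^2)^n$ the coordinates $(a_i,b_i)_{i\leq n}$ and the quadratic form $\sum a_ib_i$. A {\it Lagrangian} is an $n$-dimensional subspace on which this form vanishes. The number of Lagrangians is $\prod_{i=0}^{n-1}(2^i+1)<5\cdot2^{\binom n2}$.

For $x\in\F_2^n$, let $(\alpha_i^x,\beta_i^x)$ be $(a_i,b_i)$ if $x_i=0$, and $(b_i,a_i)$ if $x_i=1$. For a Lagrangian $L$, put
$$L(x)=\{v\in L:\beta_i^x(v)=0\mbox{ for all }i\},\qquad s(x)=\dim L(x).$$
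We need three elementary facts.
\begin{itemize}
\item[(F1)] Changing $x_i$ lowers $s(x)$ by $1$ if $\alpha_i^x$ is nonzero on $L(x)$, and raises it by $1$ otherwise. Indeed, the vectors of $L$ with $\beta_j^x=0$ for all $j\neq i$ project onto a Lagrangian of the $i$-th plane, that is, onto one of its two axes.
\item[(F2)] The Lagrangians with $s(x)=0$ are those given by an equation $\alpha^x=G_x\beta^x$ with $G_x$ alternating. We regard $G_x$ as a graph on $\{1,\dots,n\}$.
\item[(F3)] Suppose that $s(x)=0$ and that $G_x[J]$ is a perfect matching. If $x'$ is obtained by changing $x$ at both ends of one of its edges, then $s(x')=0$ and $G_{x'}[J]=G_x[J]$. Indeed, on the vectors of $L$ with $\beta_i^x=0$ for $i\notin J$, the relations in the coordinates $J$ are $\alpha_e=\beta_f$ and $\alpha_f=\beta_e$ for the edges $ef$. These are unchanged by the exchange.
\end{itemize}

We call a set $Z\subset\F_2^n$ {\it $k$-admissible for $L$} if, for each $x$ with $s(x)=0$, there is a matrix $\tilde G\in\Mat_n(R_n)$, congruent to $G_x$ modulo $2$, such that
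$$x+1_I\in Z\quad\Longrightarrow\quad\tilde G(1_I)[I]\mbox{ is $k$-degenerate.}$$

\begin{theorem}\label{cube}
For each $\eps>0$ there are $k$ and $n_0$ with the following property. If $n\geq n_0$, and $Z_L$ is $k$-admissible for $L$ for every Lagrangian $L$, then $\Ex_L\,\#Z_L\leq\eps2^n$.
\end{theorem}

\begin{proof}
Choose $L$ and $x$ uniformly at random, and suppose that $x\in Z_L$ with probability greater than $\eps$. All parameters below are bounded in terms of $\eps$, and $o(1)$ refers to $n\to\infty$.

\medskip\noindent{\it Step 1: moving to a vertex with $s(x)=0$.}
By Witt's theorem, each nonzero vector with $\beta^x=0$ lies in $L$ with probability $1/(2^{n-1}+1)$. So $\Ex\,2^{s(x)}<3$, and we may fix $r$ such that $s(x)>r$ with probability less than $\eps/2$. Moreover, with probability $1-o(1)$, every nonzero vector of $L(x)$ has $(\frac12+o(1))n$ nonzero coordinates. In that case $\alpha_i^x$ vanishes on $L(x)$ for a proportion $2^{-s(x)}+o(1)$ of the indices $i$.

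Now change random coordinates of $x$, one at a time. Each vertex reached is again uniform. By (F1), for any bounded number of steps and outside an event of probability $o(1)$, the values of $s$ follow, conditionally on $(L,x)$, the Markov chain that moves up with probability $2^{-s}$ and down otherwise. This chain is irreducible and positive recurrent, with period $2$. Hence there is an absolute constant $c>0$ such that, for all large $a$ and every starting point $s\leq r$, it is at $0$ at time $a$ or $a+1$ with probability at least $c$.

Put $\delta=c\eps/10$, choose $k$ with $2^{1-k}\leq\delta/2$, and take $a\geq a_0(k)$ large. Let $A$ denote a random set of $a$ indices. After replacing $a$ by $a+1$ if necessary, and exchanging the roles of $x$ and $x+1_A$, we have
$$\Pr\big(s(x)=0\mbox{ and }x+1_A\in Z_L\big)\geq c\eps/4-o(1).$$
Therefore the set
$$Y=\{(L,x):s(x)=0,\ {\textstyle\Pr_A}(x+1_A\in Z_L)\geq\delta\}$$
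has probability at least $\delta$.

\medskip\noindent{\it Step 2: finding a cube in $Y$.}
Choose $N$ with $2^{a^2}(5/8)^N\leq\delta/4$. Let $b$ be large in terms of $k$ and $N$, let $g>b(\delta/2)^{-2^b}$ be an integer, and put $m=bg$.

Given that $s(x)=0$, the graph $G_x$ is uniformly random. So, after removing a set of probability $o(1)$ from $Y$, we may assume the following for $(L,x)\in Y$: each pattern of adjacency to any $2m$ vertices of $G_x$ is realized by $(2^{-2m}+o(1))n$ vertices.

Let $\Omega$ be the set of triples $(L,x,J)$ with $s(x)=0$ and $J$ an ordered induced matching of $m$ edges in $G_x$. The number of such matchings in a random graph is concentrated about its mean. Hence a proportion at least $\delta-o(1)$ of $\Omega$ lies over $Y$. By (F3), the group $\F_2^m$ acts freely on $\Omega$. Fix an orbit of which a proportion at least $\delta/2$ lies over $Y$.

Divide the edges of $J$ into $b$ groups of size $g$. Choose a random vertex $x$ of the orbit, and two independent random edges $\xi_i^0,\xi_i^1$ in the $i$-th group. By Cauchy--Schwarz, with probability at least $(\delta/2)^{2^b}$, all $2^b$ vertices $x+\sum_i1_{\xi_i^{\omega_i}}$, for $\omega\in\{0,1\}^b$, lie over $Y$. By the choice of $g$, this occurs for some choice with $\xi_i^0\neq\xi_i^1$ for all $i$. We have thus found $L$, a vertex $x$, and $b$ disjoint {\it blocks} of four indices, such that changing $x$ on any union of blocks gives a point of $Y$. Each block consists of two edges of the induced matching $J$ of $G_x$. Let $\tilde G$ be the matrix provided at $x$ by admissibility.

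\medskip\noindent{\it Step 3: making the interactions constant.}
Restrict $\tilde G$ to the unions of blocks, which we parametrize by $y\in\{0,1\}^b$. Let $e$ and $f$ lie in distinct blocks $i$ and $j$, and set $y_i=y_j=1$. By (R3), the entry $\tilde G_{ef}$ modulo $2^k$ is then a multilinear polynomial of degree less than $k$ in the other variables.

Colour each set $U$ of at most $k+1$ blocks by the list of the coefficients of $\prod_{l\in U\setminus\{i,j\}}y_l$ in these polynomials, for all distinct $i,j\in U$ and all $e,f$. The number of colours depends only on $k$. Put $\Lambda=2^kk!$. By Ramsey's theorem, if $b$ is large enough, there are $N\Lambda$ blocks among which the colour depends only on $|U|$. Set $y_l=0$ for all other blocks.

Each of our polynomials is now an integral combination of products $\binom{n_1}{j_1}\binom{n_2}{j_2}\binom{n_3}{j_3}$ with $j_1,j_2,j_3<k$. Here $n_1,n_2,n_3$ count the $l$ with $y_l=1$ that lie before, between, and after $i$ and $j$. Its value modulo $2^k$ depends only on $n_1,n_2,n_3$ modulo $\Lambda$.

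Merge consecutive runs of $\Lambda$ blocks into sets $B_1,\dots,B_N$. Let $B$ be their union, and put $B(t)=\bigcup_{t_i=1}B_i$ for $t\in\F_2^N$. We conclude that, for $e\in B_i$ and $f\in B_j$ with $i\neq j$, the value of $\tilde G_{ef}(1_{B(t)})$ modulo $2^k$ is constant on $\{t_i=t_j=1\}$. The constant is even, since $e$ and $f$ are not adjacent.

\medskip\noindent{\it Step 4: applying Proposition~\ref{kernel}.}
Let $A$ be a set of $a$ indices disjoint from $J$, and put
$$K(t)=\tilde G(1_A+1_{B(t)})[A\cup B].$$
This is a matrix over $R_N$. By Step 3 and (R3), we may replace each entry joining two different sets $B_i$ by an element of $2R_N$, without changing any of the matrices $K(t)[A\cup B(t)]$ modulo $2^k$. Then $K[B]=K_0+2K_1$, where $K_0$ and $K_1$ have entries in $R_N$ and $K_0$ is block diagonal with respect to the $B_i$. Modulo $2$, the matrix $K_0$ is a perfect matching, so it is invertible over $R_N$.

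Let $\Theta$ be the diagonal matrix with entry $t_i$ on $B_i$. The inverse of $K(t)[B(t)]$, extended by zeros, is
$$\Psi=(1+2\Theta K_0^{-1}K_1)^{-1}\,\Theta K_0^{-1}.$$
Since $2\Theta$ has entries in $R_N$, properties (R1) and (R2) show that $\Psi$ has entries in $R'_N$. So does the Schur complement $M=K_{AA}-K_{AB}\Psi K_{BA}$. The matrices $M(t)$ and $K(t)[A\cup B(t)]$ have isomorphic kernels modulo $2^k$. If $g_e\in\F_2^A$ records the neighbours of $e$ in $A$, then
$$\bar M(t)=G_x[A]+\sum_it_i\omega_i,\qquad\mbox{where}\quad\omega_i=\sum_{{\rm edges}\ ef\subset B_i}(g_eg_f^T+g_fg_e^T).$$

For random $A$, the vectors $g_e$ are asymptotically independent and uniform, by Step 2. A nonzero linear form on the alternating matrices is nonzero on $\omega_i$ with probability at least $3/8-o(1)$. Hence $M$ is full, except with probability at most $2^{a^2}(5/8)^N+o(1)\leq\delta/4+o(1)$. Proposition~\ref{kernel} now gives
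$${\textstyle\Pr_{A,t}}(x+1_{B(t)}+1_A\in Z_L)\leq\delta/4+\delta/2+o(1).$$
But $(L,x+1_{B(t)})\in Y$ for every $t$, so this probability is at least $\delta$. This is a contradiction for large~$n$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{box}}

\subsection{Setup and notation}\label{setup}

Let $X$ and $D$ be as in Theorem~\ref{box}, and fix $\eps>0$. In this section $o(1)$ refers to $X\to\infty$. Put
$$\cL=\log\log D,\qquad z=\exp((\log D)^{1/100})\geq\exp((\log\log X)^2).$$
Fix $y\geq3$, and let $\Delta_1$ be the part of $|\Delta|$ composed of primes greater than $y$. If $y$ is large, then $\Delta_1$ is squarefree and prime to $d$ for all but a proportion $\eps+o(1)$ of the pairs $(E,d)$. The first assertion follows from Theorem~\ref{BS}(c). The second holds because a prime $\ell$ divides both $\Delta$ and $d$ with probability $O(\ell^{-2}+\ell^{-1}X^{-1/2})$.

The Galois fields of degree at most $768$ whose ramified primes have product at most $X^{C+2}$ have discriminant $X^{O(1)}$. By Theorem~\ref{cheb}, all but $O(X^{1/10})$ of the nontrivial ones satisfy its estimate for every $P\geq z$. We call the others {\it exceptional}. We call $E$ {\it good} if:
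\begin{itemize}
\item $\Delta_1$ is squarefree, is greater than $1$, and divides the discriminant of no exceptional field;
\item $\Gal(\Q(E[2])/\Q)=S_3$ and $\dim\Sel_2(E)\leq\cL/200$.
\end{itemize}
Apart from the requirement that $\Delta_1$ be squarefree, these conditions remove a proportion $o(1)$ of the curves. Indeed, the first excludes at most $X^{1/10+o(1)}$ values of $\Delta$, and each arises from $O(X^{1/3})$ of the $\asymp X^{5/6}$ curves. For the second we use Hilbert irreducibility and Theorem~\ref{BS}(a). We now fix a good curve $E$; all estimates will be uniform in $E$.

Divide $(z,\infty)$ into intervals of the form $(P,(1+\cL^{-2})P]$. A {\it box} is a set
$$\{m\ell_1\cdots\ell_N:\ \ell_j\in I_j\mbox{ prime},\ \ell_j\nmid\Delta\}\subset[1,D],$$
where the $I_j$ are distinct intervals of this kind, $\cL/2\leq N\leq2\cL$, and $m$ is a product of at most $\cL/50$ distinct primes, each at most $z$ and prime to $\Delta_1$.

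Distinct boxes are disjoint, and they cover all but $o(D)$ of the squarefree $d\leq D$ prime to $\Delta_1$. Indeed, the bounds on the numbers of prime factors hold for almost all $d$, by the Tur\'an--Kubilius inequality. Only $o(D)$ integers have two prime factors in one interval. Finally, the elements of such a product set differ by a factor $1+O(1/\cL)$, so the sets that cross $D$ account for $o(D)$ integers.

\subsection{The distribution of Frobenius elements and of 2-Selmer ranks}

Let $e\leq D$ be a positive squarefree integer prime to $\Delta_1$. Let $T$ be a set of at most $3\cL$ places, consisting of $\infty$, the primes up to $y$, and some prime factors of $e$. A {\it $T$-cell} is the set of primes $\ell\nmid e\Delta$ in one of our intervals that have a given image in $\prod_{v\in T}\Q_v^\times/\Q_v^{\times2}$. We call a cell {\it large} if it contains a proportion at least $(\log D)^{-10}$ of the primes of its interval. An interval has at most $2^{|T|}$ cells, so all but a proportion $O((\log D)^{-7})$ of its primes lie in large cells.

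\begin{lemma}\label{frob}
Let $V\subset H^1(\Q,E[2])$ be a subspace of dimension at most $5\cL$, whose elements are unramified at all primes greater than $y$ not dividing $e$. Let $\ell$ be a random prime in a large $T$-cell. Then, up to an error $O(1/\log D)$ in total variation:
\begin{itemize}
\item[{\rm (a)}] $\ell$ has type $0$, $1$, $3$ with probability $\frac13$, $\frac12$, $\frac16$, respectively;
\item[{\rm (b)}] given the type, the restriction $V\to H^1_\ur(\Q_\ell,E[2])$ is a uniformly random linear map, up to automorphisms of the target.
\end{itemize}
\end{lemma}

\begin{proof}
The $S_3$-module $E[2]$ is absolutely irreducible, and $H^1(S_3,E[2])=0$. So the field cut out by $E[2]$ and $V$ has Galois group $\Gamma=\Hom(V,E[2])\rtimes S_3$. It suffices to show that ${\rm Frob}_\ell$ is equidistributed among the conjugacy classes of $\Gamma$, with the stated error.

Let $\chi$ be a nontrivial irreducible character of $\Gamma$. Its restriction to $\Hom(V,E[2])$ involves at most six characters, so it factors through a group of order at most $2^6\cdot6$. At a prime dividing $\Delta_1$, inertia contains an element lying over a transposition. Such an element generates $\Gamma$ as a normal subgroup, so $\chi$ is ramified at that prime.

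The indicator function of the cell is a signed average of Dirichlet characters $\psi$ of order at most $2$, unramified outside $T$. Each $\chi\psi$ is a faithful irreducible character of a field of degree at most $768$. This field is ramified at every prime dividing $\Delta_1$, and so it is neither trivial nor exceptional. Hence the average of $\chi({\rm Frob}_\ell)$ over the cell is
$$\ll\cL^2(\log D)^{10}(\log P)\exp(-c\sqrt{\log P}),$$
the $O(\log X)$ omitted primes being negligible. Since $P\geq z$, this is smaller than any fixed power of $1/\log D$. As $\#\Gamma=(\log D)^{O(1)}$, the lemma follows from the orthogonality of characters.
\end{proof}

A {\it typed box} is the subset of a box obtained by prescribing the type of every $\ell_j$.

\begin{lemma}\label{tight}
Let $d$ be random in a typed box in which at least $\cL/7$ of the types are nonzero. Then $\dim\Sel_2(E^d)>r$ with probability $O(2^{-r})+o(1)$, where the implied constant is absolute.
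\end{lemma}

\begin{proof}
Let $T_j$ consist of $\infty$, the primes up to $y$, and the primes dividing $m\ell_1\cdots\ell_j$. Let $V_j$ be the group of classes that lie in $W_v^d$ for $v\in T_j$ and are unramified elsewhere. Then $V_N=\Sel_2(E^d)$ by (L2), and
$$\dim V_0\leq\dim\Sel_2(E)+2|T_0|\leq\cL/20.$$

If $\ell_{j+1}$ has type $0$, then $V_{j+1}=V_j$. Otherwise $\#V_{j+1}\leq4\,\#V_j$. If in addition $V_j$ maps onto $H^1_\ur$ at $\ell_{j+1}$, then (L3) and (L4) show that $V_{j+1}$ is the kernel of this map, so $\#V_{j+1}\leq\frac12\#V_j$.

Condition on all the primes other than $\ell_{j+1}$, and on the $T_j$-cell of $\ell_{j+1}$. These data determine $V_0,\dots,V_j$. If the cell is large, then by Lemma~\ref{frob} the map fails to be onto with probability at most $3/\#V_j+o(1)$. So for nonzero type, the conditional mean of $\#V_{j+1}$ is at most $\frac23\#V_j+12$.

Stop the process, and assign it the value $0$, when it meets a cell that is not large. This happens with probability $o(1)$. The mean of the final value is then at most $(2/3)^{\cL/7}2^{\cL/20}+36=36+o(1)$, and Markov's inequality completes the proof.
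\end{proof}

\subsection{Higher Selmer groups on a cube of twists}\label{twistcube}

Let $d'$ be a positive squarefree integer, and let $T$ consist of $\infty$, the primes up to $y$, and the primes dividing $d'$. Let $p_1,q_1,\dots,p_n,q_n$ be distinct primes outside $T$. Suppose that $p_i$ has type $1$, that $q_i$ has type $0$, and that $p_iq_i$ is a square in $\Q_v$ for all $v\in T$. For $x\in\F_2^n$, put
$$d_x=d'\prod_{x_i=1}p_i\prod_{x_i=0}q_i.$$
By (L2) and (L3), the condition $W_v^{d_x}$ is independent of $x$ unless $v$ is one of the $p_i$. Let $\cS$ be the group of classes satisfying these common conditions, with no condition at the $p_i$.

The plane $H^1(\Q_{p_i},E[2])$ has two isotropic lines. The unramified line is the condition for $x_i=0$, and the other is the condition for $x_i=1$. Let $b_i$ and $a_i$ be the linear forms with these respective kernels. By (L1) and (L4), the image of $\cS$ in $(\F_2^2)^n$ is a Lagrangian $L$. In the notation of \S\ref{lagr}, the group $\Sel_2(E^{d_x})$ is the preimage of $L(x)$.

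\begin{lemma}\label{lift}
If $\cS\to L$ is injective, then $\{x:r_2(E^{d_x})\geq2\}$ is $k$-admissible for $L$, for every $k$.
\end{lemma}

\begin{proof}
Let $\chi_x$ be the quadratic character attached to $d_x$, so that $E^{d_x}[2^k]=E[2^k]\otimes\chi_x$. For each $g\in\Gal(\bar\Q/\Q)$, the function $x\mapsto\chi_x(g)$ lies in $R_n$. Choose a finite quotient $\Gamma$ of the Galois group through which all these modules factor, along with all cocycles representing elements of $\cS$ or of the groups $\Sel_{2^k}(E^{d_x})$. Let $g_0\in\Gamma$ act on $E[2]$ with order $3$. Since $\chi_x(g_0)g_0-1$ is invertible, each class contains exactly one cocycle vanishing at $g_0$.

On the free $\Z/2^k\Z$-module of functions $c:\Gamma\to E[2^k]$, consider the following conditions:
\begin{itemize}
\item $c(g_0)=0$, and $c(gh)=c(g)+\chi_x(g)\,gc(h)$ for all $g$ and $h$;
\item at each $v\in T$, the restriction of $c$ is a cocycle that becomes trivial in $H^1(\Q_v,E^{d_x})$;
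\item at each $\ell\notin T$ other than the $p_i$ and $q_i$, the restriction of $c$ to inertia is a cocycle that becomes trivial in $H^1(\Q_\ell^\ur,E)$.
\end{itemize}
The last two conditions define subgroups that are independent of $x$, and every subgroup of a free $\Z/2^k\Z$-module is cut out by linear equations. So all the conditions together form a system $\Phi$ of linear equations with coefficients in $R_n$. The normalized Selmer cocycles of $E^{d_x}$ satisfy $\Phi(x)$. The solutions of the reduction of $\Phi$ modulo $2$ are the $E[2]$-valued solutions of $\Phi$. By (L2) and (L3), these are exactly the normalized cocycles of $\cS$.

We next lift $a_i$ and $b_i$. Write $p=p_i$. Let $\varphi$ be a Frobenius element at $p$, and let $\tau$ generate tame inertia. Since $p$ has type $1$, the Tate module of $E$ has a basis $e_1$, $e_2=\varphi e_1$. Then $\varphi e_2=ue_2-pe_1$, where the trace $u$ is even. Let $c_1,c_2$ be the coordinates of $c$, put $\chi=\chi_x(\varphi)$, and define
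$$\tilde b_i(c)=c_1(\tau),\qquad\tilde a_i(c)=c_1(\varphi)+\chi c_2(\varphi)+\Big(\frac u2-\chi\,\frac{p+1}2\Big)c_2(\tau).$$
These forms have coefficients in $R_n$.

Let $c$ be a Selmer cocycle for $E^{d_x}$. If $x_i=0$, then $\tilde b_i(c)=0$. If $x_i=1$, we use that $E^{d_x}(\Q_p)\otimes\Q_2/\Z_2=0$. Thus $c$ is, locally at $p$, the coboundary of some $m_1e_1+m_2e_2\in E^{d_x}[2^\infty]$. This gives
$$c_2(\tau)=-2m_2,\qquad c_1(\varphi)+\chi c_2(\varphi)=(u-\chi(p+1))m_2,$$
so $\tilde a_i(c)=0$. On $E[2]$-valued cocycles, $\tilde b_i$ detects ramification, because $c(\tau)$ is a multiple of $e_1+e_2$. The form $\tilde a_i$ vanishes on the ramified isotropic line, by the same calculation, and is nonzero on the unramified line. Hence $\tilde a_i$ and $\tilde b_i$ reduce to $a_i$ and $b_i$.

Now suppose that $s(x)=0$, and form $\tilde\alpha^x,\tilde\beta^x$ from $\tilde a,\tilde b$ as in \S\ref{lagr}. The map $\beta^x:\cS\to\F_2^n$ is bijective. So we may choose equations from $\Phi$ which, together with the $\tilde\beta_i^x$, form a square matrix that is invertible modulo $2$, and hence over $R_n$. Therefore a solution $c$ of $\Phi(x+1_I)$ is determined by $\tilde\beta^x(c)$, and satisfies
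$$\tilde\alpha^x(c)=\tilde G(1_I)\,\tilde\beta^x(c)$$
for a matrix $\tilde G\in\Mat_n(R_n)$ lifting $G_x$.

A Selmer cocycle at the vertex $x+1_I$ has $\tilde\beta_i^x(c)=0$ for $i\notin I$, and $\tilde\alpha_i^x(c)=0$ for $i\in I$. So the $2^k$-Selmer group at that vertex embeds in the kernel of $\tilde G(1_I)[I]$ modulo $2^k$. As $E(\Q)[2]=0$, this Selmer group contains $(\Z/2^k\Z)^2$ whenever $r_2\geq2$.
\end{proof}

\subsection{The proportions of curves having rank 0 and rank 1}

\noindent{\bf Proof of Theorem~\ref{box}:}
Choose $r$ so that the probability in Lemma~\ref{tight} is at most $\eps+o(1)$, and choose $n_1$ with $2^{r-n_1}\leq\eps$. Take $k$ and $n>n_1$ from Theorem~\ref{cube}, applied with $\eps2^{-n_1^2}/5$ in place of $\eps$.

Let $d$ be random in a box. By Lemma~\ref{frob}(a), up to an error $o(1)$, its types may be generated independently as follows. With probability $\frac16$ each, an index is assigned type $1$ or type $3$. With probability $\frac23$ it is declared {\it free}, and it then receives type $0$ or $1$ with equal probability. With probability $1-o(1)$, at least $\cL/7$ indices are not free and at least $n$ are free. Condition on all these choices except the types of the first $n$ free indices. We are left with $2^n$ equally likely typed boxes, indexed by $x\in\F_2^n$.

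We sample from all of them at once. Choose the primes at the other indices, let $d'$ be their product with $m$, and define $T$ as in \S\ref{twistcube}. In each of the $n$ remaining intervals, choose a $T$-cell with probability proportional to its size. These cells are large with probability $1-o(1)$. In the $i$-th cell choose independently a random prime $p_i$ of type $1$ and a random prime $q_i$ of type $0$. This gives a cube as in \S\ref{twistcube}. By Lemma~\ref{frob}(a), each $d_x$ is uniformly distributed in its typed box, up to an error $o(1)$.

Let $\cS_i\subset\cS$ consist of the classes unramified at $p_{i+1},\dots,p_n$. This group is determined by $d'$, the cells, and $p_1,\dots,p_i$. By Lemma~\ref{tight}, the group $\cS_0=\Sel_2(E^{d_0})$ has dimension at most $r$, except with probability $\eps+o(1)$. In that case Lemma~\ref{frob}(b) shows that, given the earlier choices, $a_{i+1}$ restricts to an asymptotically uniform linear form on $\cS_i$.

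In particular, $(a_1,\dots,a_{n_1})$ is injective on $\cS_0$, except with a further probability $\eps+o(1)$. Suppose that it is. Then $\cS\to L$ is injective. By (F1) we can also choose a vertex $x^*$ with $s(x^*)=0$, supported on the first $n_1$ coordinates and independent of the $p_i$ with $i>n_1$.

For $i>n_1$, the map $\beta^{x^*}$ identifies $\cS_{i-1}$ with $\F_2^{i-1}$. The restriction of $a_i$ to $\cS_{i-1}$ then lists the edges of $G_{x^*}$ from $i$ to the earlier vertices. So, given $d'$, the cells, and $p_1,\dots,p_{n_1}$, the graph $G_{x^*}$ is asymptotically uniform among the graphs with a prescribed restriction to the first $n_1$ vertices. Each Lagrangian therefore occurs with at most $5\cdot2^{n_1^2}$ times its uniform probability, up to $o(1)$.

Lemma~\ref{lift} and Theorem~\ref{cube} now show that $r_2(E^{d_x})\geq2$ with total probability at most $3\eps+o(1)$. Moreover, by (F1), $\dim\Sel_2(E^{d_x})$ is even at exactly half the vertices of each cube. By the Cassels--Tate pairing, it has the same parity as $r_2(E^{d_x})$. Summing over the boxes and the good curves, and then letting $\eps\to0$, proves the theorem. $\Box$

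\vspace{2ex}\noindent{\bf Proof of Theorem~\ref{main}:}
The curves with $H_\theta<X$ are the twists $E^d$ with $E$ twist-minimal, $H(E)<X$, and $d<(X^{1/\theta}/H(E))^{1/6}$. Their number is $\asymp X^{5/6}D$, where $D=X^{(1/\theta-1)/6}$.

Those with $2^{-j-1}X\leq H(E)<2^{-j}X$ have $d<2^{(j+1)/6}D$, and so make up a proportion $O(2^{-2j/3})$. For each fixed $j$, this part of the region can be approximated arbitrarily well by finitely many sums and differences of rectangles $\{H(E)<uX,\ d\leq vD\}$, with $u,v>0$ fixed. Theorem~\ref{box} applies to each rectangle. Hence the curves with $r_2=0$ and those with $r_2=1$ each have density $1/2$. Theorem~\ref{converse} completes the proof. $\Box$

\section{Proof of Theorem \ref{naive}}

We find curves of root number $-1$ that are not counted by Theorem~\ref{BS}(b). For $E=E_{A,B}$, put
$$\delta_v(d)=w_v(E)\,w_v(E^d)\,(-\Delta,d)_v,$$
where the last factor is the Hilbert symbol. Then $w(E)w(E^d)=\prod_v\delta_v(d)$.

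\subsection{Local root numbers at 2}

\begin{lemma}\label{two}
We have $\delta_2(-1)=1$ and $\delta_2(2)=\delta_2(-2)=-1$ in each of the following cases:
\begin{itemize}
\item[{\rm (i)}] $A\equiv0$ and $B\equiv2\pmod4$;
\item[{\rm (ii)}] $A\equiv1\pmod4$ and $B\equiv\pm A\pmod8$;
\item[{\rm (iii)}] $B\equiv0\pmod8$ and $A+B\equiv5$ or $9\pmod{16}$.
\end{itemize}
\end{lemma}

\begin{proof}
The Kramer--Tunnell formula \cite[Thm.~1.5]{DD2}, combined with \cite[Lem.~2.9]{MR}, states that
$$\delta_2(d)=(-1)^{\dim W_2^1/(W_2^1\cap W_2^d)}.$$
In cases (i) and (ii), $f$ is irreducible over $\Q_2$. Let $K=\Q_2(\rho)$, where $f(\rho)=0$. Then $H^1(\Q_2,E[2])$ is the group $K^\times/\Q_2^\times K^{\times2}$, of order $4$. Each $W_2^d$ is one of its two isotropic lines, and contains the class of $x-\rho$ whenever $f(x)\in d\,\Q_2^{\times2}$. It suffices to show that each of $W_2^{\pm1}$ differs from each of $W_2^{\pm2}$.

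(i) Here $\rho$ is a uniformizer, and $2$ has valuation $3$. An element $\gamma$ has trivial class exactly when $\gamma N(\gamma)$ is a square. Also, $1+\pi$ is not a square if $\pi$ has valuation $1$ or $5$.

For odd $x$, the values $f(x)$ meet every unit square class. The element $1-\rho/x$ has nontrivial class, even after multiplication by any unit congruent to $1$ modulo $2$. For $x=\pm\frac12$, we have $f(x)\in\pm2\,\Q_2^{\times2}$, and $\gamma=1\mp2\rho$ has square norm. Since $\rho^4\equiv2\rho\pmod4$, we have $\gamma(1+\rho^2)^2\equiv1+2\rho^2\pmod4$. So the class of $\gamma$ is nontrivial, and it differs from the previous classes.

(ii) Changing the sign of $B$ is the twist by $-1$, so we may take $B\equiv A\pmod8$. The field $K$ is unramified. For a unit $\gamma$, write $\gamma^7=1+2\kappa(\gamma)$. The image of $\kappa(\gamma)$ in $\F_8/\F_2$ depends only on the class of $\gamma$. Modulo $4$, we have $1+\rho\equiv-\rho^3$ and $\rho^7\equiv2\rho^2-1$.

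One of $f(0)$ and $f(4)$ is $1$ modulo $8$, and $f(-1)\equiv-1\pmod8$. So both of $W_2^{\pm1}$ contain a class with $\kappa=\rho^2$. For odd $u$ we have $f(u/2)\in10u\,\Q_2^{\times2}$. So both of $W_2^{\pm2}$ contain a class $1-2\rho/u$, which has $\kappa=\rho$.

(iii) Here $f$ has a root in $8\Z_2$. Moving it to the origin gives a model $y^2=xg(x)$, where $g(x)=x^2+ax+b$, with $a\equiv B$ and $b\equiv A\pmod{16}$. Let $J^d\subset\Q_2^\times/\Q_2^{\times2}$ be the image of $E^d(\Q_2)$ under the descent map for the associated $2$-isogeny. It is generated by $b$ and the values $g(x)$ with $xg(x)\in d\,\Q_2^{\times2}$. By local duality, the root number formula of \cite[\S5]{DD2} reads
$$w_2(E)=(-1)^{\dim J^1}(a,-b)_2\,(-2a,a^2-4b)_2,$$
with the two symbols replaced by $(-2,-b)_2$ if $a=0$. Hence $\delta_2(d)=(d,b)_2\,(-1)^{\dim J^1+\dim J^d}$.

For $\ord_2x\leq-2$, $\ord_2x=-1$, $\ord_2x=1$, and $\ord_2x\geq2$, the square class of $g(x)$ is $1$, $5$, $5b$, and $b$, respectively. For a unit $x$, we have $g(x)\equiv x^2+a+b\pmod{16}$. Then $xg(x)$ has square class $\pm(1+a+b)$, which is $\pm6$ by hypothesis. Thus $J^{\pm1}=\langle b\rangle$ and $J^{\pm2}=\langle5\rangle$. Since $b\equiv1\pmod4$, we have $(-1,b)_2=1$ and $(\pm2,b)_2=(-1)^{\dim J^1}$. The lemma follows.
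\end{proof}

\subsection{A lower bound on the proportion of curves having rank 0 or 1}

Let $\mathcal G$ be the family of curves $E_{A,B}$ such that:
\begin{itemize}
\item $\Delta<0$;
\item $(A,B)$ satisfies one of the conditions of Lemma~\ref{two};
\item at every odd prime, the model is minimal and has Kodaira type ${\rm I}_0$, ${\rm I}_1$, ${\rm II}$, ${\rm I}_3$, or ${\rm IV}$.
\end{itemize}
These curves are twist-minimal. The first condition has density $4/5$, and the second has measure $\frac1{16}+\frac1{16}+\frac1{64}=\frac9{64}$.

By Tate's algorithm, the types ${\rm I}_0$, ${\rm I}_1$, ${\rm II}$ have total measure $1-p^{-2}$ at an odd prime $p$, and the types ${\rm I}_3$, ${\rm IV}$ have total measure $(p-1)p^{-4}$. (At $p=3$, the reduction is bad exactly when $3\mid A$. If then $3\mid f(r)$, the type is ${\rm II}$ when $9\nmid f(r)$, and is ${\rm IV}$ when $9\,\|\,f(r)$ and $9\mid f'(r)$.) Keeping the second contribution only for $p=3,5,7$, we find from Theorem~\ref{BS}(c) that $\mathcal G$ has density at least
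$$\frac45\cdot\frac9{64}\cdot\frac8{\pi^2}\cdot\frac{37}{36}\cdot\frac{151}{150}\cdot\frac{393}{392}>.0945.$$

Let $E\in\mathcal G$ and $d\in\{-1,2,-2\}$. Then $\delta_\infty(d)=1$. At an odd prime $p$ the twist is unramified, so $\delta_p(d)=\big(\frac dp\big)^{\ord_p\Delta-f_p}$, where $f_p$ is the conductor exponent. By Ogg's formula, $\ord_p\Delta-f_p$ is $0$ or $2$. Lemma~\ref{two} therefore gives
$$w(E)=w(E^{-1})=-w(E^2)=-w(E^{-2}).$$
Thus exactly one of $E$ and $E^2$ has root number $-1$, and neither is counted in Theorem~\ref{BS}(b). Both have height less than $X$ when $H(E)<X/64$. The number of curves of height less than $X$ is asymptotic to a constant times $X^{5/6}$. So the curves of root number $-1$ have lower density at least
$$\frac{.5501}2+\frac{.0945}{32}>.278.$$

Outside a set of density zero we have $E(\Q)[5]=0$. For such curves, the parity theorem gives
$$\#\Sel_5(E)\geq1+4\cdot{\bf 1}_{w(E)=-1}+24\cdot{\bf 1}_{\dim\Sel_5(E)\geq2}.$$
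By Theorem~\ref{BS}(a), the curves with $\dim\Sel_5(E)\geq2$ have upper density at most $(5-4\cdot.278)/24=.162$. Hence $r_5(E)\leq1$ for at least $83.8\%$ of curves, and Theorem~\ref{naive} follows from Theorem~\ref{converse}. $\Box$

\section{Conclusion and future work}

Every curve counted in Theorems~\ref{main} and~\ref{naive} has $r_p(E)\leq1$ for some prime $p$. The preprint \cite{OA3} asserts the full leading term formula of Birch and Swinnerton-Dyer under this hypothesis. Granting that result, both theorems hold for the full conjecture.

The case $\theta=1$ of Theorem~\ref{main} remains open. Our proof needs an unbounded number of twists of comparable height, while under the naive height a typical curve has only boundedly many. Equidistribution of root numbers would raise the bound in Theorem~\ref{naive} to $87.5\%$. To reach $100\%$, it appears that one needs information on higher Selmer groups of the twist-minimal curves themselves.

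\begin{thebibliography}{99}

\bibitem{BS2} M.~Bhargava and A.~Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, {\it Ann.\ of Math.} {\bf 181} (2015), 191--242.

\bibitem{BS5} M.~Bhargava and A.~Shankar, The average size of the 5-Selmer group of elliptic curves is 6, and the average rank is less than 1, arXiv:1312.7859.

\bibitem{BSZ} M.~Bhargava, C.~Skinner, and W.~Zhang, A majority of elliptic curves over $\Q$ satisfy the Birch and Swinnerton-Dyer conjecture, arXiv:1407.1826.

\bibitem{BT} A.~Burungale and Y.~Tian, Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI, arXiv:2612.09147.

\bibitem{DD} T.~Dokchitser and V.~Dokchitser, On the Birch--Swinnerton-Dyer quotients modulo squares, {\it Ann.\ of Math.} {\bf 172} (2010), 567--596.

\bibitem{DD2} T.~Dokchitser and V.~Dokchitser, Root numbers and parity of ranks of elliptic curves, {\it J.\ reine angew.\ Math.} {\bf 658} (2011), 39--64.

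\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf, and M.~Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, {\it SIAM J.\ Comput.} {\bf 42} (2013), 2305--2328.

\bibitem{KMR1} Z.~Klagsbrun, B.~Mazur, and K.~Rubin, Disparity in Selmer ranks of quadratic twists of elliptic curves, {\it Ann.\ of Math.} {\bf 178} (2013), 287--320.

\bibitem{KMR2} Z.~Klagsbrun, B.~Mazur, and K.~Rubin, A Markov model for Selmer ranks in families of twists, {\it Compos.\ Math.} {\bf 150} (2014), 1077--1106.

\bibitem{LOS} R.~J.~Lemke Oliver and A.~Smith, Faithful Artin induction and the Chebotarev density theorem, arXiv preprint, 2024.

\bibitem{MR} B.~Mazur and K.~Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, {\it Invent.\ Math.} {\bf 181} (2010), 541--575.

\bibitem{OA1} OpenAI, The Selmer converse for elliptic curves at every prime, preprint, September 2026, {\tt github.com/openai/math}.

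\bibitem{OA2} OpenAI, Goldfeld's analytic density conjecture and the 2-converse for elliptic curves, preprint, September 2026, {\tt github.com/openai/math}.

\bibitem{OA3} OpenAI, Exact Birch--Swinnerton-Dyer formula from low Selmer corank, preprint, October 2026, {\tt github.com/openai/math}.

\bibitem{PR} B.~Poonen and E.~Rains, Random maximal isotropic subspaces and Selmer groups, {\it J.\ Amer.\ Math.\ Soc.} {\bf 25} (2012), 245--269.

\bibitem{Sm1} A.~Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, arXiv:2207.05674 and arXiv:2207.05143.

\bibitem{Sm2} A.~Smith, The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture, arXiv:2503.17619.

\bibitem{TV} T.~Tao and V.~Vu, {\it Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{TZ} T.~Tao and T.~Ziegler, The inverse conjecture for the Gowers norm over finite fields in low characteristic, {\it Ann.\ Comb.} {\bf 16} (2012), 121--188.

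\end{thebibliography}

\end{document}
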